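# Sections of the Cube that Miss the Centre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an affine subspace of $\mathbb R^n$, of any dimension, at distance $t$ from the centre of the unit cube $Q_n$. We show that

$$|F\cap Q_n|\ge 1\quad\text{if } t\le \tfrac1{16},\qquad\qquad |F\cap Q_n|\ge \tfrac15\quad\text{if } t\le\tfrac12 .$$

Both estimates come from an extension of Vaaler's theorem to sections through an arbitrary interior point. A consequence for inhomogeneous linear forms is recorded.

A.M.S. Subject Classification: 52A20, 52A40, 60E15

## §0. Introduction.

Write $Q=Q_n=[-\frac12,\frac12]^n$, and let $|\cdot|$ denote both the Euclidean norm and volume in the appropriate dimension. Vaaler [V] showed that $|H\cap Q|\ge1$ for every linear subspace $H$. His theorem was extended to $\ell_p^n$ balls by Meyer and Pajor [Me-P], and to bodies with few faces by Ball and Pajor [B-P]. It has recently acquired a version for surface area [Z] and a dual version [I]; for the largest sections see [Vu]. All of these results concern subspaces through the centre.

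V. Milman asked for the extremal volumes of sections at a prescribed distance $t$ from the centre (see [K-K] and the survey [N-T]). If $t>\frac12$ the section may be empty. König and Rudelson [K-R] proved that for $t\le\frac12$ it cannot be small, provided that the codimension is fixed.

**Theorem 1.** For each $d$ there is $\varepsilon(d)>0$ such that $|F\cap Q_n|\ge\varepsilon(d)$ whenever $n>d$ and $F$ is an affine subspace of codimension $d$ at distance at most $\frac12$ from the origin.

For hyperplanes they obtained $\frac1{17}$, which was raised to $\sqrt6\,e^{-\sqrt6}=0.211\ldots$ in [M-T-W]. Their general constant tends to zero as $d$ grows, while convexity alone gives only $(1-2t)^{\dim F}$. This leaves open the true behaviour of $\varepsilon(d)$. We know of no earlier bound, for any $t>0$, that is independent of both the dimension and the codimension.

It turns out that there is no dependence on $d$ at all, and that Vaaler's bound itself survives in a ball of fixed radius.

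**Theorem 2.** Let $F$ be an affine subspace of $\mathbb R^n$ with $1\le\dim F<n$, at distance $t$ from the origin. Then

$$|F\cap Q_n|\ \ge\ \begin{cases}1&\text{if } t\le \frac1{16},\\[2pt] \frac15&\text{if } t\le\frac12 .\end{cases}$$

In the first case equality holds exactly when $F$ is parallel to a coordinate subspace.

**Remark.** The first statement solves the minimum half of Milman's problem for $t\le\frac1{16}$, in every dimension and codimension. We do not determine the best values of the two constants.

The lines $y_1+y_2=\sqrt2\,t$ in the plane show that $\frac1{16}$ cannot be replaced by anything above $\frac{\sqrt2-1}2=0.207\ldots$. Hyperplanes orthogonal to the main diagonal show that $\frac15$ cannot be replaced by anything above $\sqrt{6/\pi}\,e^{-3/2}=0.308\ldots$. Adding coordinates that vanish on $F$ carries these examples to any codimension. So the best $\varepsilon(d)$ lies between $0.2$ and $0.309$ for all $d$. For $d=1$ the constant of [M-T-W] is slightly better than ours.

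By Fubini's theorem, the first statement also shows that coordinate subspaces have the smallest $t$-neighbourhoods in $Q$, among linear subspaces of a given dimension, when $t\le\frac1{16}$. For hyperplanes this was proved, in a longer range, by Barthe and Koldobsky [B-K].

Theorem 2 rests on an estimate that is valid throughout the cube. Put

$$\Lambda(\lambda)=\log\int_{-1/2}^{1/2}e^{\lambda s}\,ds,\qquad I(s)=\sup_{\lambda\in\mathbb R}\big(\lambda s-\Lambda(\lambda)\big).$$

Thus $-I(s)$ is the largest entropy of a distribution on $[-\frac12,\frac12]$ with mean $s$.

**Theorem 3.** If the affine subspace $F$ passes through the interior point $x$ of $Q_n$, then

$$|F\cap Q_n|\ \ge\ \exp\Big(-\sum_1^n I(x_i)\Big)\ \ge\ e^{-2|x|^2}\prod_1^n(1-4x_i^2).$$

For $x=0$ this is Vaaler's theorem. No value of the function $I$ can be decreased. Indeed, take $x=(s,\dots,s)$ and let $F$ be the hyperplane through $x$ orthogonal to the diagonal. By the local limit theorem, $e^{nI(s)}|F\cap Q_n|$ has a finite positive limit.

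The plan of the proof resembles that of Ball and Pajor [B-P]. They compare a section of the cube with a member of a family of more tractable objects, estimate that member by Hölder's inequality, and choose the parameter last. Their family consists of the $\ell_p^n$ balls, and the comparison depends on central symmetry through the peakedness theorem of Kanter [Ka].

Here the family consists of the exponential weights $e^{\langle\lambda,y\rangle}$ on the cube, which are compared with a Gaussian one coordinate at a time. Without symmetry, the comparison controls only the heaviest of a family of parallel sections. Varying $\lambda$ then recovers the prescribed section, by convex duality. To reach the exact bound $1$, we leave some coordinates out of the comparison and treat them by Jensen's inequality, which plays the part of the Hölder step in [B-P].

Several ingredients have earlier sources. Exponential weights of maximal entropy were used to approximate volumes of polytopes by Barvinok and Hartigan [B-H]. Contractions of Gaussian space were used to find large fibres in the cube by Klartag [Kl], following Gromov [G]. The one-dimensional step in Lemma 5 is in the spirit of the dispersive ordering of Lewis and Thompson [L-T].

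## §1. The entropy bound.

Fix a linear subspace $H$ of $\mathbb R^n$ with $1\le\dim H<n$. Let $E=H^\perp$, let $P$ be the orthogonal projection onto $E$, and set

$$f(x)=|Q\cap(H+x)|.$$

Then $f(x)=f(Px)$. On $E$, the function $f$ is upper semicontinuous, compactly supported and, by the Brunn–Minkowski inequality, log-concave.

Throughout, $Z$ is a random variable with density $\varphi(s)=e^{-\pi s^2}$ and distribution function $\Phi$, and

$$p_\lambda(s)=e^{\lambda s-\Lambda(\lambda)}\,\mathbf 1_{[-1/2,1/2]}(s).$$

The density $p_\lambda$ has mean $\Lambda'(\lambda)$ and variance $\Lambda''(\lambda)$. The product formula for $\sinh$ gives $\Lambda(\lambda)=\sum_{j\ge1}\log(1+\lambda^2/4\pi^2j^2)$, from which $\Lambda''\le\frac1{12}$.

**Lemma 4.** For each real $\lambda$ there is a strictly increasing, 1-Lipschitz function $T$ such that $T(Z)$ has density $p_\lambda$.

**Proof.** Let $T$ be the increasing map that carries $\varphi$ to $p_\lambda$. Put $\alpha=p_\lambda(-\frac12)=\lambda/(e^\lambda-1)$, with $\alpha=1$ when $\lambda=0$. Since $p_\lambda'=\lambda p_\lambda$ on the interval, $p_\lambda(T(z))=\alpha+\lambda\Phi(z)$. Also $T'(z)=\varphi(z)/p_\lambda(T(z))$, so we must show that

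$$\varphi(z)\le\alpha+\lambda\Phi(z).\tag{1}$$

Now

$$\varphi(z)-\lambda\Phi(z)=\mathbb E\,(-2\pi Z-\lambda)\mathbf 1_{\{Z\le z\}}\le\mathbb E\,(2\pi Z-\lambda)_+ .$$

Let $L_1,L_2$ be independent logistic variables, so that $\mathbb P(L_i>s)=(1+e^s)^{-1}$, and let $W=L_1+L_2$. Then

$$\mathbb E\,(W-\lambda)_+=\int_{\mathbb R}\mathbb P(L_1>s,\ L_2>\lambda-s)\,ds=\int_0^\infty\frac{dw}{(1+w)(e^\lambda+w)}=\alpha .$$

The logistic law is a scale mixture of Gaussians [A-M], and hence so is the law of $W$. Explicitly, the characteristic function of $W$ is

$$\prod_{j\ge1}(1+\xi^2/j^2)^{-2}=\mathbb E\,e^{-\xi^2V},\qquad V=\sum_{j\ge1}\frac{\epsilon_j+\epsilon_j'}{j^2},$$

where the $\epsilon_j,\epsilon_j'$ are independent standard exponential variables. So $W$ is distributed as $RZ$, with $R\ge0$ independent of $Z$. Since $\mathbb EW_+=1$ and $\mathbb EZ_+=1/2\pi$, we have $\mathbb ER=2\pi$. Jensen's inequality in $R$ now gives

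$$\alpha=\mathbb E\,(RZ-\lambda)_+\ge\mathbb E\,(2\pi Z-\lambda)_+ ,$$

which proves (1). $\square$

For integrable log-concave functions $q_1,\dots,q_n$ on the line, define

$$M(q_1,\dots,q_n)=\sup_{a\in\mathbb R^n}\int_{H+a}\prod_1^n q_i(y_i)\,dy .$$

**Lemma 5.** If $q_j=p_\lambda$, then $M(q_1,\dots,q_n)$ does not increase when $q_j$ is replaced by $\varphi$.

**Proof.** If $e_j\in H$, then $q_j$ enters only through the factor $\int q_j$, which is $1$ for both functions. If $e_j\perp H$, it enters only through the factor $\sup q_j$, and $\sup p_\lambda\ge1=\sup\varphi$. So assume that neither holds, and fix $a$.

Integrating first over the sets where $y_j$ is constant, we may write

$$\int_{H+a}q(y_j)\prod_{i\ne j}q_i(y_i)\,dy=\int_{\mathbb R} q(s)g(s)\,ds,$$

where $g$ does not depend on $q$. By Prékopa's theorem [Pr], which says that marginals of log-concave functions are log-concave, $g$ is log-concave. It is also integrable, because the $q_i$ decay exponentially and $y\mapsto(y_i)_{i\ne j}$ is injective on $H$. Hence there is a real $m$ such that $g$ is non-decreasing on $(-\infty,m)$ and non-increasing on $(m,\infty)$.

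Take $T$ from Lemma 4 and put $\tau=T(m)-m$. Translation by $\tau e_j$ changes no coordinate except the $j$th, so

$$\int_{H+a+\tau e_j}p_\lambda(y_j)\prod_{i\ne j}q_i(y_i)\,dy=\int p_\lambda(s+\tau)g(s)\,ds=\mathbb E\,g\big(m+T(Z)-T(m)\big).$$

For $z\ne m$, the point $m+T(z)-T(m)$ lies between $m$ and $z$ and is not equal to $m$. The last expectation is therefore at least $\mathbb E\,g(Z)$. This is the integral over $H+a$ with $\varphi$ in the $j$th place. $\square$

The next lemma passes from the heaviest section to the prescribed one. For $J\subset\{1,\dots,n\}$, write $y_J=(y_i)_{i\in J}$ and $Q_J=[-\frac12,\frac12]^J$. Let $G$ be the Gaussian vector in $H$ with density $e^{-\pi|z|^2}$.

**Lemma 6.** For every interior point $x$ of $Q$ and every $J$,

$$f(x)\ \ge\ \exp\Big(-\sum_{i\notin J}I(x_i)\Big)\ \inf_{\mu\in\mathbb R^J}\ \mathbb E\Big[e^{\langle\mu,G_J\rangle+\pi|G_J|^2}\,\mathbf 1_{Q_J}(x_J+G_J)\Big].$$

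**Proof.** Call the right side $\kappa$, and let $\lambda\in E$. The function $\langle\lambda,y\rangle$ is constant on each translate of $H$, so

$$\sup_a e^{\langle\lambda,a\rangle}f(a)=M\big(e^{\Lambda(\lambda_1)}p_{\lambda_1},\dots,e^{\Lambda(\lambda_n)}p_{\lambda_n}\big).$$

Apply Lemma 5 to each $i\notin J$ in turn. Then choose the translate with $a_i=x_i$ for $i\in J$ and $a_i=0$ otherwise. This bounds the supremum from below by

$$\exp\Big(\sum_{i\notin J}\Lambda(\lambda_i)+\langle\lambda_J,x_J\rangle\Big)\int_H e^{\langle\lambda_J,z_J\rangle}\,\mathbf 1_{Q_J}(x_J+z_J)\,e^{\pi|z_J|^2-\pi|z|^2}\,dz .$$

Since $\Lambda(\lambda_i)\ge\lambda_ix_i-I(x_i)$, we obtain

$$\sup_{a\in E}e^{\langle\lambda,a\rangle}f(a)\ge\kappa\,e^{\langle\lambda,x\rangle}\qquad\text{for all }\lambda\in E.$$

On $E$, the function $-\log f$ is proper, convex and lower semicontinuous, so it equals its second Legendre transform. In other words,

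$$f(x)=\inf_{\lambda\in E}\ \sup_{a\in E}\ e^{\langle\lambda,a-x\rangle}f(a),$$

and this is at least $\kappa$. $\square$

It remains to estimate $I$. The bound below is the integral of Cohen's approximation [C] to the inverse Langevin function.

**Lemma 7.** If $|\eta|<1$, then $e^{-I(\eta/2)}\ge\omega(\eta)$, where $\omega(\eta)=(1-\eta^2)e^{-\eta^2/2}$.

**Proof.** By symmetry take $\eta>0$. We have $\Lambda'(\lambda)=\frac12L(\lambda/2)$, where $L(u)=\coth u-1/u$. Hence the derivative of $I(\eta/2)$ is $u(\eta)=L^{-1}(\eta)$. The derivative of $-\log\omega$ is $U(\eta)=\eta(3-\eta^2)/(1-\eta^2)$. Both functions $I(\eta/2)$ and $-\log\omega$ vanish at $0$, so it is enough to show that $u<U$ on $(0,1)$.

This holds near $0$, where $u=3\eta+\frac95\eta^3+\cdots$ and $U=3\eta+2\eta^3+\cdots$. Suppose that the graphs first meet at $\eta>0$; then $u'(\eta)\ge U'(\eta)$. But the identity $L'=1-L^2-2L/u$ gives, at that point,

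$$u'=\frac{3-\eta^2}{(1-\eta^2)^2}<\frac{3+\eta^4}{(1-\eta^2)^2}=U',$$

a contradiction. $\square$

**Proof of Theorem 3.** Take $J=\emptyset$ in Lemma 6, and apply Lemma 7 with $\eta=2x_i$. $\square$

## §2. The lower bounds in the inscribed ball.

Theorem 3 degenerates as $x$ approaches the centre of a facet. We correct this by applying it to a smaller box inside $Q$.

**Lemma 8.** Let $0<\ell_i\le1$, $0\le\eta_i<1$ and $y_i=1-\ell_i(1-\eta_i)$ for $1\le i\le n$. Then, for every unit vector $\theta\in E$,

$$f(y/2)\ \ge\ \Big(\sum_1^n\theta_i^2\ell_i^2\Big)^{-1/2}\prod_1^n\ell_i\,\omega(\eta_i).$$

**Proof.** Let $D$ be the diagonal matrix with entries $\ell_i$. The affine map $w\mapsto\big(\frac{1-\ell_i}2+\ell_iw_i\big)_i$ carries $Q$ onto $\prod[\frac12-\ell_i,\frac12]\subset Q$, and carries $D^{-1}H+\eta/2$ onto $H+y/2$. On that subspace it multiplies volume by

$$\frac{\det D}{\sqrt{\det(PD^2P|_E)}},$$

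since the denominator is the Jacobian of the induced map between the orthogonal complements. All eigenvalues of $PD^2P|_E$ are at most $1$, and the smallest is at most $\langle D^2\theta,\theta\rangle$. Hence the determinant is at most $\sum\theta_i^2\ell_i^2$. Now apply Theorem 3 to $D^{-1}H+\eta/2$. $\square$

**Proof of Theorem 2 for $t\le\frac12$.** The set $\{x\in E: f(x)\ge\frac15\}$ is closed and convex. To show that it contains the ball of radius $\frac12$ in $E$, it suffices to find, for each unit vector $\theta\in E$, a point $y$ with $\langle y,\theta\rangle=1$ and $f(y/2)\ge\frac15$. After reflecting and permuting coordinates, assume that $\theta_1\ge\dots\ge\theta_n\ge0$.

*Case 1: $\theta_1\le\sqrt3/2$.* Use Lemma 8 with

$$\eta_i=\min(\theta_i,\tfrac25),\qquad \ell_i=\frac{1-\theta_i}{1-\eta_i},$$

so that $y=\theta$. We have

$$\sum\theta_i^2\ell_i^2=1-\sum\theta_i^2(1-\ell_i^2)\le\prod\big(1-\theta_i^2+\theta_i^2\ell_i^2\big).$$

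Since $\sum\theta_i^2=1$, it is enough to check that, for each $i$,

$$\frac{\ell_i\,\omega(\eta_i)}{\sqrt{1-\theta_i^2+\theta_i^2\ell_i^2}}\ \ge\ 5^{-\theta_i^2}.\tag{2}$$

Write $s=\theta_i$. If $s\le\frac25$, the left side of (2) is $\omega(s)$. The function $-s^{-2}\log\omega(s)$ is increasing, and at $\frac25$ it is less than $1.59<\log5$. So (2) holds in this range.

If $s>\frac25$, squaring and taking logarithms turns (2) into $v(s)\ge\log N(s)$, where

$$v(s)=2s^2\log5+\log(1-s)+2\log\tfrac75-\tfrac4{25},\qquad N(s)=1+s+\tfrac{25}9s^2(1-s).$$

On $[\frac25,1]$ the function $N$ is concave, so $\log N$ lies below its tangent $\sigma$ at $s=0.44$. At that point

$$v=0.55630\ldots,\quad \sigma=0.55454\ldots,\quad v'=1.0468\ldots,\quad \sigma'=1.0516\ldots.$$

The derivative $v''=4\log5-(1-s)^{-2}$ changes sign once, from positive to negative, at a point $s_*\in(0.6,0.61)$. There are three ranges.

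- On $[\frac25,s_*]$, convexity gives $v-\sigma\ge0.0017-0.005\cdot0.17>0$.
- On $[s_*,0.8]$, the function $v-\sigma$ is concave and positive at both ends, since $v(0.8)>0.96$ and $\sigma(0.8)<0.94$.
- On $[0.8,\sqrt3/2]$, concavity and the values at the ends give $v>0.91$, while $N\le1+\frac{\sqrt3}2+\frac{25}9\cdot\frac4{27}<2.28<e^{0.83}$.

This proves (2).

*Case 2: $\theta_1>\sqrt3/2$.* Put $s=\sqrt{1-\theta_1^2}<\frac12$. If $s=0$, then $H\perp e_1$ and $f(e_1/2)=f(0)\ge1$. Otherwise let

$$r=1-\frac{2(1-\theta_1)}s=1-\frac{2s}{1+\theta_1}\ \in\ (2\sqrt3-3,\,1).$$

Use Lemma 8 with $\ell_1=rs/\theta_1$ and $\eta_1=\frac12$, and with $\ell_i=1$ and $\eta_i=\theta_i/2s$ for $i\ge2$. Then

$$\langle y,\theta\rangle=\theta_1-\frac{rs}2+\frac s2=1,\qquad \sum\theta_i^2\ell_i^2=s^2(1+r^2).$$

Also $\sum_{i\ge2}\eta_i^2=\frac14$, so $\prod_{i\ge2}\omega(\eta_i)\ge\omega(\frac12)$. Therefore

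$$f(y/2)\ \ge\ \frac9{16}\,e^{-1/4}\,\frac{r}{\theta_1\sqrt{1+r^2}}\ >\ 0.438\,\frac{r}{\theta_1\sqrt{1+r^2}}.$$

If $s\le\frac25$, then $r>0.58$, so $r/\sqrt{1+r^2}>\frac12$ and the bound exceeds $0.219$. If $s>\frac25$, then $\theta_1<0.917$ and $r/\sqrt{1+r^2}>0.42$, so the bound exceeds $0.2$. $\square$

To obtain the exact bound near the centre, we must win back the factor $\exp(-\sum I(x_i))$. This is done by keeping a set $J$ of coordinates in Lemma 6. Let $c_i=|Pe_i|^2$ be the diagonal entries of $P$, and put

$$h(p)=-\tfrac12\log(1-p)-\frac{\pi}{12}\,\frac p{1-p},\qquad \rho(b)=\tfrac12\log(1+b)+\log\Big(1-\frac b4\Big).$$

Both functions vanish at $0$ and are concave, on $[0,1)$ and $[0,\frac12]$ respectively. For $h$ this is because $\pi/6>\frac12$.

**Lemma 9.** Let $x$ be an interior point of $Q$ and let $J\subset\{1,\dots,n\}$.

(a) If $p=\sum_Jc_i<1$, then

$$\log f(x)\ge h(p)-\sum_1^nI(x_i).$$

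(b) If $\tau=\sum_J(1-c_i)\le\frac13$ and $|x_i|\le\frac1{16}$ for $i\in J$, then for some $b\in[\tau,\frac12]$,

$$\log f(x)\ge\rho(b)-\sum_{i\notin J}I(x_i).$$

**Proof.** Let $P_J$ be the $J\times J$ principal submatrix of $P$, and let $S=\mathrm{Id}-P_J$. Then $G_J$ is a centred Gaussian vector with covariance $S/2\pi$.

(a) The matrix $S$ is invertible, and $A=S^{-1}-\mathrm{Id}$ is positive semidefinite. The expectation in Lemma 6 equals

$$(\det S)^{-1/2}\int_{Q_J}\exp\Big(\langle\mu,y-x_J\rangle-\pi\big\langle A(y-x_J),y-x_J\big\rangle\Big)\,dy .$$

Choose $\nu_i$ with $\Lambda'(\nu_i)=x_i$, and let $q=\prod_Jp_{\nu_i}$. Under $q$ the coordinates are independent, with means $x_i$ and variances at most $\frac1{12}$. Moreover $\int q\log q=\sum_JI(x_i)$. By Jensen's inequality with respect to $q$, the integral is at least

$$\exp\Big(-\sum_JI(x_i)-\frac\pi{12}\operatorname{tr}A\Big).$$

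If $p_1,p_2,\dots$ are the eigenvalues of $P_J$, then

$$-\tfrac12\log\det S-\frac\pi{12}\operatorname{tr}A=\sum_l h(p_l)\ge h(p),$$

because $h$ is concave and $h(0)=0$.

(b) Now $\operatorname{tr}S=\tau$. Put $B=S(\mathrm{Id}-S)^{-1}$ and $b=\operatorname{tr}B$, so that $\tau\le b\le\tau/(1-\tau)\le\frac12$. Let $W$ be a centred Gaussian vector with covariance $B/2\pi$. Diagonalising $S$ shows that the expectation in Lemma 6 equals

$$\det(\mathrm{Id}+B)^{1/2}\ \mathbb E\big[e^{\langle\mu,W\rangle}\mathbf 1_{Q_J}(x_J+W)\big].$$

The determinant is at least $1+b$. The indicator equals $1$ on the symmetric event $\{\max_J|W_i|\le\frac7{16}\}$, and on that event the exponential may be replaced by $\cosh\langle\mu,W\rangle\ge1$.

Let $\gamma$ be a standard Gaussian variable. The bound $\mathbb P(|\gamma|>z)\le\sqrt{2/\pi}\,z^{-1}e^{-z^2/2}$ shows that $z^2\,\mathbb P(|\gamma|>z)$ decreases for $z\ge\sqrt2$. Hence $\beta^{-1}\,\mathbb P(\sqrt\beta\,|Z|>\frac7{16})$ increases on $(0,\frac12]$. Its value at $\beta=\frac12$ is

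$$2\,\mathbb P\big(|\gamma|>\tfrac78\sqrt\pi\big)<2\,\mathbb P(|\gamma|>1.55)<\tfrac14 .$$

So $\mathbb P(|W_i|>\frac7{16})\le B_{ii}/4$ for each $i$, and the event has probability at least $1-b/4$. $\square$

**Proof of Theorem 2 for $t\le\frac1{16}$.** Write $F=H+x$ with $x\in E$, so that $|x|=t$. By Lemma 7, $I(s)\le6.1s^2$ for $|s|\le\frac1{16}$. Also $|x_i|=|\langle x,Pe_i\rangle|\le t\sqrt{c_i}$. Hence, for every set $K$ of indices,

$$\sum_KI(x_i)\le0.024\,\min\Big(1,\sum_Kc_i\Big).\tag{3}$$

Suppose first that $\frac13\le\sum_Jc_i\le\frac23$ for some $J$. Since $h(\frac13)>0.07$ and $h(\frac23)>0.025$, concavity, Lemma 9(a) and (3) give $f(x)>1$.

Suppose now that there is no such $J$. Then no $c_i$ lies in $[\frac13,\frac23]$. Let $J_0=\{i:c_i>\frac23\}$, and put

$$m=\sum_{i\notin J_0}c_i,\qquad \tau_0=\sum_{i\in J_0}(1-c_i).$$

We have $m<\frac13$, since otherwise adding the terms of $m$ one at a time would produce a sum in $[\frac13,\frac23]$.

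If $\tau_0\ge\frac16$, there is $J\subset J_0$ with $\frac16\le\sum_J(1-c_i)\le\frac13$. Indeed, either a single term is at least $\frac16$, or we can again add terms one at a time. Since $\rho(\frac16)>0.034$ and $\rho(\frac12)>0.069$, concavity, Lemma 9(b) and (3) give $f(x)>1$.

Finally, let $\tau_0<\frac16$. The trace of $P$ is the integer $\dim E$, and it equals $\#J_0-\tau_0+m$. Therefore $m=\tau_0$. Apply Lemma 9(b) with $J=J_0$. By concavity $\rho(b)\ge2\rho(\frac12)\,b\ge0.13\,\tau_0$, so (3) gives

$$\log f(x)\ge(0.13-0.024)\,\tau_0\ge0 .$$

Equality forces $m=\tau_0=0$. Then every $c_i$ is $0$ or $1$, and $H$ is a coordinate subspace. Conversely, for a coordinate subspace the section is a unit cube. $\square$

## §3. An application to linear forms.

Vaaler's theorem estimates the volume of the set on which given homogeneous linear forms are all small. Theorems 2 and 3 allow the forms to be inhomogeneous. Let $u_1,\dots,u_n$ span $\mathbb R^k$, and let $\Delta=\det\big(\sum u_i\otimes u_i\big)$. For $a\in[-1,1]^n$, let $\kappa(a)$ be the largest of the following numbers that applies:

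$$1\quad(\text{if }|a|\le\tfrac18),\qquad \tfrac15\quad(\text{if }|a|\le1),\qquad e^{-|a|^2/2}\prod_1^n(1-a_i^2).$$

**Theorem 10.** The body

$$C=\{z\in\mathbb R^k:\ |\langle z,u_i\rangle-a_i|\le1\ \text{ for all } i\}$$

has volume at least $2^k\Delta^{-1/2}\kappa(a)$. Consequently, the system

$$|\langle z,u_i\rangle-a_i|\le1+\tfrac12\|u_i\|_1,\qquad 1\le i\le n,$$

has at least $2^k\Delta^{-1/2}\kappa(a)$ solutions $z\in\mathbb Z^k$.

**Proof.** The map $z\mapsto\frac12(\langle z,u_i\rangle-a_i)_i$ takes $\mathbb R^k$ onto an affine subspace $F$ through $-a/2$. It takes $C$ onto $F\cap Q_n$, and multiplies volume by $2^{-k}\sqrt\Delta$. The first assertion now follows from Theorems 2 and 3; when $k=n$, the section is the whole cube. For the second, observe that the unit cubes centred at the integer solutions cover $C$. $\square$

**Remark.** If $\sum|u_i|^2\le k$, then $\Delta\le1$ by the inequality of the means. So the bound $|C|\ge2^k$, which is the case $p=2$ of the theorem of [B-P], continues to hold when the slabs are moved off centre, provided that $\sum a_i^2\le\frac1{64}$. This condition involves neither the dimension nor the number of faces.
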